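\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{indentfirst}

\title{Local resilience for perfect matchings in random Steiner systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We determine asymptotically the local resilience of a uniformly random Steiner system with respect to perfect matchings. Fix $1\le d<t<k$, and let $\mu_d(k)$ be the relative minimum $d$-degree threshold for perfect matchings in $k$-uniform hypergraphs. We show that almost every Steiner system $S(t,k,n)$ with $k\mid n$ has the following property: every subsystem which keeps a $(\mu_d(k)+o(1))$-fraction of the blocks through each $d$-set contains a perfect matching. The constant $\mu_d(k)$ is best possible. In particular, for all $2\le t<k$, almost every such system has a perfect matching, which was previously known for $k<2t$.
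\end{abstract}

\section{Introduction}

A \emph{Steiner system} $S(t,k,n)$ is a $k$-uniform hypergraph ($k$-graph, for short) on $n$ vertices in which every set of $t$ vertices lies in exactly one edge. Its edges are also called \emph{blocks}. A \emph{perfect matching}, or parallel class, is a set of edges which partitions the vertex set. For $0\le j\le t$, every $j$-set of vertices of a Steiner system lies in exactly
$$\Delta_j:=\binom{n-j}{t-j}\Big/\binom{k-j}{t-j}$$
blocks. Keevash \cite{KeevashExistence} proved that for large $n$ a Steiner system exists whenever all of these numbers are integers. Throughout, $2\le t<k$ are fixed, and we only consider those $n$ which meet this condition and are divisible by $k$.

A Steiner system need not have a perfect matching. Even for triple systems (that is, for $t=2$ and $k=3$) there are infinitely many examples without one \cite{BH}, although Montgomery \cite{Montgomery} showed that every large triple system has a matching which misses at most four vertices. One is thus led to ask about a typical system. Kwan \cite{Kwan} proved that almost all Steiner triple systems have a perfect matching, and Ferber and Kwan \cite{FKresolvable} proved that almost all of them can be nearly decomposed into perfect matchings. Very recently, Hou and Zhang \cite{HZ} obtained a full decomposition of almost every $S(t,k,n)$ with $k<2t$ (for triple systems, see also \cite{STSres}). For $k\ge 2t$, and already for $S(2,4,n)$, the existence of a single perfect matching in a typical system appears to have been open.

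There is a reason for this dividing line. The absorbing method relies on small pairs of matchings which cover the same vertices. A configuration of $e$ blocks which covers each of its vertices twice has $ke/2$ vertices, and the density of a Steiner system is of order $n^{t-k}$. So one expects only about $n^{e(t-k/2)}$ copies of it, and for $k\ge 2t$ this is far too few.

In dense hypergraphs, perfect matchings can be forced by degree conditions. For a $k$-graph $H$, let $\delta_d(H)$ be the minimum, over all $d$-sets of vertices, of the number of edges containing that set. Let $m_d(k,n)$ be the least integer such that every $k$-graph $H$ on $n$ vertices with $\delta_d(H)\ge m_d(k,n)$ has a perfect matching, and put
$$\mu_d(k):=\lim_{n\to\infty,\ k\mid n} m_d(k,n)\Big/\binom{n-d}{k-d}.$$
This limit exists \cite{FKDirac}, and $1/2\le \mu_d(k)\le 1-1/k$ by a standard parity construction and a theorem of Daykin and H\"aggkvist \cite{DH}. For example, $\mu_1(3)=5/9$ \cite{HPS}, and $\mu_d(k)=1/2$ for $d\ge k/2$ \cite{Pikhurko}. In other words, an adversary who removes edges from the complete $k$-graph must remove about a $(1-\mu_d(k))$-fraction of the edges through some $d$-set in order to destroy all the perfect matchings. This fraction is called the \emph{local resilience}. Ferber and Kwan \cite{FKDirac} transferred these degree conditions to the binomial random $k$-graph, for edge probabilities at least $\max\{n^{-k/2+\gamma},Cn^{2-k}\}$ with $\gamma>0$ fixed and $C$ large. At density $n^{t-k}$, their first restriction again reads $k<2t$.

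Our main result is that a typical Steiner system is as resilient as the complete hypergraph, for every choice of the parameters.

\begin{theorem}\label{main}
Let $1\le d<t<k$ and $\eps>0$. There exists $c>0$ such that for all sufficiently large $n$, a uniformly random Steiner system $S$ with parameters $(t,k,n)$ on the vertex set $[n]$ satisfies the following with probability at least $1-e^{-cn^t}$: Every spanning subhypergraph $H\subseteq S$ with $\delta_d(H)\ge(\mu_d(k)+\eps)\Delta_d$ contains a perfect matching.
\end{theorem}

For instance, a typical Steiner triple system still has a perfect matching after up to a $(4/9-\eps)$-fraction of the triples at each vertex are deleted in any way. Taking $d=1$ and removing perfect matchings one at a time, we also answer the existence question.

\begin{corollary}
For all $2\le t<k$, almost every $S(t,k,n)$ has a perfect matching, and in fact at least $(1-\mu_1(k)-o(1))\Delta_1$ pairwise edge-disjoint ones.
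\end{corollary}

The constant in Theorem \ref{main} cannot be lowered for any Steiner system.

\begin{theorem}\label{tight}
Let $1\le d<t<k$ and $\eps>0$, and let $n$ be sufficiently large. Every $S(t,k,n)$ has a spanning subhypergraph $H$ with $\delta_d(H)\ge(\mu_d(k)-\eps)\Delta_d$ and with no perfect matching.
\end{theorem}

\begin{proof}
Take a $k$-graph $G$ on $[n]$ with $\delta_d(G)\ge(\mu_d(k)-\eps/2)\binom{n-d}{k-d}$ and with no perfect matching. Let $\pi$ be a uniformly random permutation of $[n]$, and let $H$ consist of the blocks $B$ with $\pi(B)\in G$. Then $H$ has no perfect matching.

Fix a $d$-set $D$ and condition on the restriction of $\pi$ to $D$. The expected number of edges of $H$ containing $D$ is at least $(\mu_d(k)-\eps/2)\Delta_d$. Exchanging two of the remaining values of $\pi$ changes this number by at most $2\Delta_{d+1}=O(\Delta_d/n)$. By Lemma \ref{bounded} below, it is less than $(\mu_d(k)-\eps)\Delta_d$ with probability $e^{-\Omega(n)}$. A union bound over $D$ finishes the proof.
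\end{proof}

\section{Notation}

We identify a hypergraph with its set of edges, and write $H[Y]$ for the subhypergraph induced by $Y$. Logarithms are natural, and $\Ent$ denotes Shannon entropy. Asymptotic notation refers to $n\to\infty$, and whp means with probability $1-o(1)$. We always take $n$ to be sufficiently large.

From now on we fix $d,t,k$ and $\eps$, write $\mu=\mu_d(k)$ and $V=[n]$, and assume (as we may) that $\eps\le1/2$. Let $\mathcal S$ be the set of all Steiner systems $S(t,k,n)$ on $V$. We put
$$Q=\binom kt,\qquad N=\binom{n-t}{k-t},\qquad p=\frac1N,\qquad b=\Delta_0=\Theta(n^t).$$
Thus $b$ is the number of blocks, and $\Delta_j=p\binom{n-j}{k-j}$ for $0\le j\le t$.

For $A_1,\ldots,A_k\subseteq V$, let $e_H(A_1,\ldots,A_k)$ be the number of tuples $(v_1,\ldots,v_k)\in A_1\times\cdots\times A_k$ with $\{v_1,\ldots,v_k\}\in H$. A \emph{fractional perfect matching} is a nonnegative weighting of the edges in which the weights at each vertex sum to $1$.

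We call a spanning subhypergraph $H$ of $S\in\mathcal S$ a \emph{Dirac subsystem} if $\delta_d(H)\ge(\mu+\eps)\Delta_d$. Since $\mu\ge1/2$, double counting shows that a Dirac subsystem satisfies
\begin{equation}\label{degree}
\delta_1(H)\ge\Delta_1/2\qquad\text{and}\qquad b/2\le|H|\le b=n\Delta_1/k.
\end{equation}
Also, for $v\in V$ and $Y\subseteq V$, the number of blocks of $S$ which contain $v$ and meet $Y\setminus\{v\}$ is at most
\begin{equation}\label{meet}
|Y|\Delta_2\le k|Y|\Delta_1/n.
\end{equation}

Finally, the following parameters are used throughout:
$$J=\left\lceil\frac{n^2}{\log^2n}\right\rceil,\qquad m=\left\lceil\frac{n}{\log^2n}\right\rceil,\qquad \ell=\left\lceil\frac{n}{\log^3n}\right\rceil,\qquad u=\frac1{\log^4n}.$$

\section{Outline}

The proof uses no absorbers. Suppose that too many Steiner systems have a Dirac subsystem without a perfect matching. Choose such a system $S$ at random, let $H$ be such a subsystem, and let $e_1,e_2,\ldots$ be independent uniform edges of $H$. Consider an observer who sees $e_1,\ldots,e_i$, but sees neither $S$ nor $H$. Let $\varphi$ be the distribution of $e_{i+1}$ from the point of view of this observer, and let $G$ be the $k$-graph of those $k$-sets to which $\varphi$ gives probability $\Omega(n^{-k})$. We establish three facts.

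First, for a suitable $i$ between $J$ and $2J$, the next $m$ edges look to the observer like independent samples from $\varphi$. In effect, they contain a binomial random subhypergraph of $G$.

Second, $G$ is likely to be dense and to nearly satisfy the degree condition for a perfect matching. Indeed, most edges of $H$ lie in $G$. There are only $e^{o(n^2)}$ possibilities for $G$, and a union bound shows that $S$ is not concentrated on any of them.

Third, there is a very well spread random matching in $G$ which can be completed to a perfect matching by edges that have already been seen. To construct it, we use the observed edges to cover everything outside a random set of about $un$ vertices, and then match the rest of this set inside $G$. The randomness of the set improves the spread by a factor of $u$. This gain is essential, since $m$ is smaller than the size of a perfect matching.

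By the theorem of Frankston, Kahn, Narayanan and Park, the next $m$ edges contain one of these matchings with positive probability. All the sampled edges belong to $H$, so this is a contradiction.

\section{Tools and Preliminary Results}

We first state the results that we quote, and then prove the lemmas behind the three facts above.

\subsection{Concentration inequalities}

Both of the following can be found in \cite{McDiarmid}.

\begin{lemma}[Chernoff's inequality]\label{chernoff}
If $X$ is binomial and $0<a<1$, then
$$\Pr[X\le(1-a)\E X]\le e^{-a^2\E X/2}\qquad\text{and}\qquad\Pr[X\ge(1+a)\E X]\le e^{-a^2\E X/3}.$$
\end{lemma}

\begin{lemma}[Bounded differences]\label{bounded}
Let $X$ be a function of $r$ independent random variables which changes by at most $a$ when one variable is changed. Then, for $z>0$,
$$\Pr[|X-\E X|\ge z]\le2\exp\left(-\frac{2z^2}{ra^2}\right).$$
The same holds, with a different absolute constant in the exponent, for a function of a uniformly random permutation of $r$ elements which changes by at most $a$ under a transposition.
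\end{lemma}

\subsection{Matchings and spread distributions}

We need a special case of a theorem of Molloy and Reed \cite{MR}.

\begin{theorem}\label{colouring}
Fix $k$ and let $\Delta$ be sufficiently large. If a $k$-graph has maximum degree $\Delta$ and every pair of vertices lies in at most two edges, then its edges can be partitioned into at most $(1+\Delta^{-1/(2k)})\Delta$ matchings.
\end{theorem}

A random subset $M$ of a finite set $X$ is called \emph{$q$-spread} if $\Pr[F\subseteq M]\le q^{|F|}$ for all $F\subseteq X$. The next theorem is due to Frankston, Kahn, Narayanan and Park \cite{FKNP}.

\begin{theorem}\label{FKNP}
There is an absolute constant $K_0$ with the following property. Let $r\ge2$, and let $M$ be a $q$-spread random subset of $X$ which always has at most $r$ elements. If each element of $X$ is selected independently with probability at least $K_0q\log r$, then with probability at least $1/2$ the selected set contains a possible value of $M$.
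\end{theorem}

Kang, Kelly, K\"uhn, Osthus and Pfenninger \cite{KKKOP}, and independently Pham, Sah, Sawhney and Simkin \cite{PSSS}, showed that an $s$-graph on $r$ vertices, with $s\mid r$, has an $O(r^{1-s})$-spread random perfect matching if its relative minimum degree exceeds $\mu_1(s)$ by a constant. Since $\mu_1(s)\le1-1/s$, this includes the following.

\begin{theorem}\label{spreadDirac}
For every $s\ge3$ there is a constant $C_s$ such that, for all sufficiently large $r$ divisible by $s$, every $s$-graph $P$ on $r$ vertices with $\delta_1(P)\ge(1-\frac1{2s})\binom{r-1}{s-1}$ has a $(C_s/r^{s-1})$-spread random perfect matching.
\end{theorem}

\subsection{Exchangeable sequences}

A sequence of random variables is \emph{exchangeable} if its distribution is invariant under permutations of the terms. Conditioning on an initial segment of such a sequence makes the next few terms almost independent. This is the `pinning' or `correlation rounding' argument of Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. We include a proof of the version that we need.

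\begin{lemma}\label{pinning}
Let $e_1,\ldots,e_{2J+1}$ be an exchangeable sequence of random $k$-subsets of $V$. There is an index $i$ with $J\le i\le2J-m$ for which the following holds. Write $\omega=(e_1,\ldots,e_i)$, and let $\varphi_\omega$ and $\psi_\omega$ be the conditional distributions, given $\omega$, of $e_{i+1}$ and of $(e_{i+1},\ldots,e_{i+m})$, respectively. Then the total variation distance satisfies
$$\E\, d_{TV}\big(\psi_\omega,\varphi_\omega^{\otimes m}\big)=O\big((\log n)^{-1/2}\big).$$
\end{lemma}

\begin{proof}
Let $h_j=\Ent(e_{j+1}\mid e_1,\ldots,e_j)$, so that $0\le h_j\le k\log n$. By exchangeability,
$$h_{j+1}\le\Ent(e_{j+2}\mid e_2,\ldots,e_{j+1})=h_j.$$
Hence one of the indices $i=J+jm$ with $0\le j<\lfloor J/m\rfloor$ satisfies $h_i-h_{i+m}\le k\log n/\lfloor J/m\rfloor$.

All $m$ marginals of $\psi_\omega$ equal $\varphi_\omega$. Therefore, the expected Kullback--Leibler divergence of $\psi_\omega$ from $\varphi_\omega^{\otimes m}$ is
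$$mh_i-\Ent(e_{i+1},\ldots,e_{i+m}\mid\omega)=\sum_{j=0}^{m-1}(h_i-h_{i+j})\le m(h_i-h_{i+m})=O\left(\frac{m^2\log n}{J}\right).$$
The last expression is $O(1/\log n)$, and the lemma follows from the inequalities of Pinsker and Jensen.
\end{proof}

\subsection{Properties of random Steiner systems}

Keevash \cite{KeevashExistence,KeevashCounting} determined the number of Steiner systems up to a factor of $e^{o(b)}$.

\begin{theorem}\label{count}
We have $\log|\mathcal S|=b\,(\log N-(Q-1)+o(1))$.
\end{theorem}

The only property of a random system that we use is an upper tail bound.

\begin{definition}
Let $\gamma>0$ and $g:\binom Vk\to[0,1]$. We say that $S\in\mathcal S$ is \emph{$\gamma$-heavy} on $g$ if
$$\sum_{B\in S}g(B)>p\sum_{B\in\binom Vk}g(B)+\gamma b.$$
\end{definition}

To bound the number of heavy systems we use a weighted form of the entropy argument of Linial and Luria \cite{LL}. The idea of comparing such a bound with Keevash's count appears in \cite{Kwan}.

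\begin{lemma}\label{tail}
Fix $0<\gamma<1$. For every $g:\binom Vk\to[0,1]$, at most $e^{-\gamma^2b/5}|\mathcal S|$ Steiner systems are $\gamma$-heavy on $g$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the family of these systems. We may assume that it is nonempty, and we let $S$ be a uniformly random member. Put $\eta=\gamma/2$ and $a=p\sum_Bg(B)$, and note that $a\le b$. Give each $k$-set $B$ the weight $e^{\eta g(B)}\in[1,2]$. For a $t$-set $T$, let $W_T\ge N$ be the total weight of the $k$-sets containing $T$, and let $B_T$ be the block of $S$ containing $T$.

Assign independent uniform labels $x_T\in[0,1]$ to the $t$-sets, and reveal the blocks $B_T$ in decreasing order of the labels. Call $T$ \emph{new} if it lies in no block revealed before its turn. If $T$ is not new, then $B_T$ is already known. If $T$ is new, then $B_T$ is \emph{available}, meaning that it contains $T$ and none of its $t$-subsets lies in a previously revealed block. Let $Z_T$ be the total weight of the available $k$-sets.

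For any random variable $X$ and any positive weights on its possible values, Jensen's inequality shows that $\Ent(X)$ plus the expected logarithm of the weight of $X$ is at most the logarithm of the total weight. Each block of $S$ contains exactly one new $t$-set. So the chain rule, averaged over the labels, gives
\begin{equation}\label{chain}
\log|\mathcal A|+\eta\,\E\sum_{B\in S}g(B)\le\sum_T\E\big[\mathbf 1_{\{T\text{ is new}\}}\log Z_T\big].
\end{equation}

Fix $S$, $T$ and $x_T=x$. The set $T$ is new exactly when the other $t$-subsets of $B_T$ have smaller labels, which has probability $x^{Q-1}$. Condition on this event. Call a $k$-set $B\supseteq T$ \emph{generic} if it shares at most $t$ vertices with every block of $S$. If $B$ is not generic, then some $v\in B\setminus T$ lies in the block through a $t$-subset of $B\setminus\{v\}$. So there are only $O(n^{k-t-1})=O(N/n)$ such sets $B$.

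If $B$ is generic, then its $Q-1$ subsets of size $t$ other than $T$ lie in distinct blocks, all different from $B_T$. It is available exactly when all $Q(Q-1)$ of the $t$-subsets of these blocks have labels smaller than $x$. Hence the conditional expectation of $Z_T$ is at most $W_T(x^{Q(Q-1)}+O(1/n))$. By Jensen's inequality, the term of $T$ in \eqref{chain} is at most
$$\int_0^1x^{Q-1}\log\Big(W_T\big(x^{Q(Q-1)}+O(1/n)\big)\Big)\,dx=\frac{\log W_T-(Q-1)+o(1)}{Q},$$
where the error term does not depend on $T$ or $g$.

Since $e^{\eta y}\le1+(\eta+\eta^2)y$ for $0\le y\le1$, we have
$$\log W_T\le\log N+(\eta+\eta^2)\,p\sum_{B\supseteq T}g(B).$$
There are $Qb$ sets $T$, and each $k$-set contains $Q$ of them. So by Theorem \ref{count}, the right hand side of \eqref{chain} is at most $\log|\mathcal S|+(\eta+\eta^2)a+o(b)$. The left hand side is at least $\log|\mathcal A|+\eta(a+\gamma b)$. It follows that
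$$\log(|\mathcal A|/|\mathcal S|)\le(\eta^2-\eta\gamma+o(1))b\le-\gamma^2b/5.\qedhere$$
\end{proof}

\begin{definition}
A system $S\in\mathcal S$ is \emph{$\gamma$-uniform} if for all $A_1,\ldots,A_k\subseteq V$ we have
$$e_S(A_1,\ldots,A_k)\le p|A_1|\cdots|A_k|+\gamma pn^k.$$
\end{definition}

\begin{corollary}\label{uniform}
Fix $0<\gamma<1$. At most $2^{kn}e^{-\gamma^2b/5}|\mathcal S|$ Steiner systems are not $\gamma$-uniform.
\end{corollary}

\begin{proof}
For each choice of $A_1,\ldots,A_k$, apply Lemma \ref{tail} with $g(B)$ equal to the proportion of the $k!$ orderings of $B$ which lie in $A_1\times\cdots\times A_k$. Then use $k!\,b\le pn^k$.
\end{proof}

\subsection{Properties of Dirac subsystems}

Here we show that a sparse sample from a Dirac subsystem has almost perfect matchings on all large sets of vertices. As in the work of Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite{AFHRRS}, we get there through fractional matchings.

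\begin{lemma}\label{fractional}
There are constants $0<\gamma_0<1$ and $K$ for which the following holds. Let $H$ be a Dirac subsystem of a $\gamma_0$-uniform Steiner system, and let $V'\subseteq V$ have size at least $n-n/\log n$. Then $H[V']$ has a fractional perfect matching in which every weight is at most $K/\Delta_1$.
\end{lemma}

\begin{proof}
Choose a multiple $L\ge24k^2/\eps$ of $k$ so large that, with $L'=L-k$, every $k$-graph on $L'$ vertices with minimum $d$-degree at least $(\mu+\eps/2)\binom{L'-d}{k-d}$ has a perfect matching. Put
$$\gamma_0=\frac{\eps}{8(2L^2)^k},\qquad K=8k+\frac1{\gamma_0},\qquad n'=|V'|.$$
For a weighting $x:H[V']\to[0,K/\Delta_1]$, write $x(v)=\sum_{e\ni v}x(e)$. The vectors $(x(v))_{v\in V'}$ form a compact convex set. By the separation theorem, it suffices to find, for each $y\in\mathbb R^{V'}$, such a weighting with $\sum_vy_vx(v)\ge\sum_vy_v$. Given $y$, list $V'$ as $v_1,\ldots,v_{n'}$ in nonincreasing order of $y$. By summation by parts, it is enough to arrange that
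\begin{equation}\label{prefix}
x(v_1)+\cdots+x(v_j)\ge j\quad\text{for all }j\le n',\quad\text{with equality for }j=n'.
\end{equation}

Let $w=\lfloor n'/L\rfloor$. Split the first $L'w$ vertices of the list into consecutive intervals $Y_1,\ldots,Y_{L'}$ of size $w$, and let $Y_0$ be the set of all other vertices of $V$. Then $|Y_0|\le(k+1)n/L$. Define a $k$-graph $R$ on $[L']$ by making $\{i_1,\ldots,i_k\}$ an edge whenever $e_H(Y_{i_1},\ldots,Y_{i_k})\ge\gamma_0pn^k$.

We claim that $R$ has a perfect matching. Fix distinct $i_1,\ldots,i_d\in[L']$, and let $z$ be the number of edges of $R$ which contain them. As $H$ is a Dirac subsystem,
$$\sum_{0\le i_{d+1},\ldots,i_k\le L'}e_H(Y_{i_1},\ldots,Y_{i_k})\ge w^d(\mu+\eps)\Delta_d\,(k-d)!=(\mu+\eps-o(1))\,pw^dn^{k-d}.$$
By uniformity, each term is at most $p\prod_j|Y_{i_j}|+\gamma_0pn^k$. The terms with a zero or a repeated index have $\sum\prod_j|Y_{i_j}|\le(3k^2/L)w^dn^{k-d}$. Every other term either comes from an edge of $R$ or is at most $\gamma_0pn^k$. Therefore
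$$(k-d)!\,zw^k\ge\left(\mu+\eps-\frac{3k^2}L-o(1)\right)w^dn^{k-d}-L^k\gamma_0n^k\ge\left(\mu+\frac\eps2\right)w^dn^{k-d},$$
where we used $n\le2Lw$. Since $n/w\ge L$, we get $z\ge(\mu+\eps/2)\binom{L'-d}{k-d}$, which proves the claim.

We take $x$ to be the sum of two weightings. For the first, fix a perfect matching of $R$. For each of its edges, distribute a total weight of $w$ equally among the edges of $H$ which have one vertex in each of the corresponding $k$ intervals. An edge receives at most $w/(\gamma_0pn^k)\le1/(\gamma_0\Delta_1)$, and this weighting contributes exactly $w$ to $\sum_{v\in Y_i}x(v)$ for each $i\in[L']$.

For the second, let $\kappa=(n'-L'w)/(kw)\in[1,2]$. By \eqref{degree} and \eqref{meet}, each $v\in Y_1$ lies in at least $\Delta_1/4$ edges of $H$ which avoid $Y_0$. For each such $v$, distribute a total weight of $\kappa$ equally among these edges. An edge receives at most $8k/\Delta_1$ in this way, so all the weights of $x$ are at most $K/\Delta_1$.

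It remains to check \eqref{prefix}. We have $\sum_vx(v)=L'w+k\kappa w=n'$, and $x(v)=0$ for $v\in Y_0\cap V'$. This deals with $j\ge L'w$. For $j\le w$, we use that $x(v)\ge\kappa\ge1$ on $Y_1$. Finally, if $iw<j\le(i+1)w$ with $1\le i<L'$, then the intervals $Y_1,\ldots,Y_i$ already contribute at least $iw+\kappa w\ge j$.
\end{proof}

\begin{definition}\label{defcover}
Let $E$ be a $k$-graph on $V$. A vertex $v$ is \emph{attached} to $Y\subseteq V$ if there are $\ell$ edges $e\in E$ containing $v$ for which the sets $e\setminus\{v\}$ are pairwise disjoint subsets of $Y$. We say that $E$ is \emph{covering} if:
\begin{enumerate}
\item for every $V'\subseteq V$ with $|V'|\ge n-n/\log n$, some matching of $E[V']$ covers all but at most $n^{1-1/(40k)}$ vertices of $V'$;
\item every vertex is attached to $V$;
\item for every $Y\subseteq V$ with $|Y|\ge(1-\frac1{10k})n$, all but at most $\log^3n$ vertices are attached to $Y$.
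\end{enumerate}
\end{definition}

\begin{lemma}\label{sample}
Let $H$ be a Dirac subsystem of a $\gamma_0$-uniform Steiner system, and let $e_1,\ldots,e_J$ be independent uniformly random edges of $H$. Then whp $\{e_1,\ldots,e_J\}$ is covering.
\end{lemma}

\begin{proof}
For Property 1, fix $V'$ and take a fractional perfect matching $x$ from Lemma \ref{fractional}, extended by zero to the rest of $H$. Consider a batch of $\lceil n^{1.1}\rceil$ of the samples, and retain each sampled edge $e$ independently with probability $x(e)\Delta_1/K$. For every $v\in V'$, the number of retained samples containing $v$ is binomial with mean
$$\lambda=\frac{\lceil n^{1.1}\rceil\Delta_1}{K|H|}=\Theta(n^{0.1}).$$
By Lemma \ref{chernoff}, whp all of these numbers are $(1\pm n^{-0.04})\lambda$. A sample contains a given pair of vertices with probability at most $\Delta_2/|H|=O(n^{-2})$, so whp no pair lies in three samples of the batch. The expected number of pairs of equal samples in the batch is $O(n^{0.2})$, so whp there are at most $\sqrt n$ of them.

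After discarding repetitions, we whp have a $k$-graph on $V'$ with at least $(1-2n^{-0.04})\lambda|V'|/k$ edges and with maximum degree at most $(1+n^{-0.04})\lambda$, to which Theorem \ref{colouring} applies. The largest of the resulting matchings misses at most $n^{1-1/(30k)}$ vertices of $V'$.

Let $Z$ be the least number of vertices of $V'$ missed by a matching inside $V'$ formed from the batch. We have shown that whp $Z\le n^{1-1/(30k)}$. Changing one sample changes $Z$ by at most $k$, so Lemma \ref{bounded} gives $\Pr[|Z-\E Z|\ge n^{0.9}]\le e^{-n^{0.6}}$. These two facts imply that
$$\Pr\big[Z>n^{1-1/(40k)}\big]\le e^{-n^{0.6}}.$$
The $J$ samples contain at least $n^{0.8}$ disjoint batches, and the probability that all of them fail is at most $e^{-n^{1.4}}$. A union bound over $V'$ gives Property 1.

For Properties 2 and 3, fix $Y$ with $|Y|\ge(1-\frac1{10k})n$ and a set $A$ of $r$ vertices, where $1\le r\le\lceil\log^3n\rceil$. Expose the samples in order, maintaining for each $v\in A$ a family of edges through $v$, which is initially empty. A sample $e$ is added to the family of $v$ if $v\in e$, the set $e\setminus\{v\}$ lies in $Y\setminus A$, and this set is disjoint from all the edges already in that family.

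As long as every family has fewer than $\ell$ edges, at most $n/(5k)$ vertices are forbidden for each $v$. By \eqref{degree} and \eqref{meet}, each $v\in A$ then has at least $\Delta_1/4$ suitable edges, and no edge is suitable for two vertices. So the next sample is added to some family with probability at least $r\Delta_1/(4b)\ge r/(2n)$. The probability that no vertex of $A$ ends up attached to $Y$ is therefore at most
$$\Pr\big[\mathrm{Bin}(J,r/(2n))<r\ell\big]\le\exp\left(-\frac{rn}{16\log^2n}\right).$$
Taking $r=1$ and $Y=V$, and summing over the $n$ choices of $A$, gives Property 2. Taking $r=\lceil\log^3n\rceil$, and summing over the at most $2^nn^r$ choices of $Y$ and $A$, gives Property 3.
\end{proof}

\subsection{Spread completions}

Let $E$ and $G$ be $k$-graphs on $V$. A matching $M\subseteq G$ is a \emph{completion} of $E$ if the set of vertices not covered by $M$ has a perfect matching in $E$. A $d$-set is \emph{poor} in $G$ if it lies in fewer than $(\mu+\eps/2)\binom{n-d}{k-d}$ edges of $G$.

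The proof of the next lemma combines two known devices. Passing to subsets of constant size is taken from Ferber and Kwan \cite{FKDirac} and Lang \cite{Lang}. Covering down into a random set is a step of iterative absorption, and it was used to construct spread distributions in \cite{KKKOP,PSSS}.

\begin{lemma}\label{completion}
There are constants $\zeta,C>0$ for which the following holds. If $E$ is covering and $G$ has at most $\zeta\binom nd$ poor $d$-sets, then there is a $(Cu/n^{k-1})$-spread random completion $M\subseteq G$ of $E$.
\end{lemma}

\begin{proof}
Let $s\ge10k$ be a sufficiently large multiple of $k$, and let $\zeta=s^{-d-4}/2$. Call an $s$-set \emph{good} if it induces a subhypergraph of $G$ with a perfect matching, and \emph{bad} otherwise.

We first show that few $s$-sets are bad. Fix a $d$-set $D$ which is not poor, and choose $s-d$ vertices of $V\setminus D$ uniformly and independently. Whp they are distinct. The proportion of the $\binom{s-d}{k-d}$ selections from them which form an edge of $G$ with $D$ has mean at least $\mu+\eps/2-o(1)$, and it changes by at most $k/s$ when one vertex is changed. By Lemma \ref{bounded}, it is less than $\mu+\eps/4$ with probability at most $2e^{-\eps^2s/(13k^2)}$. Hence a uniformly random $s$-set fails to induce minimum $d$-degree at least $(\mu+\eps/4)\binom{s-d}{k-d}$ with probability at most
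$$s^d\big(\zeta+2e^{-\eps^2s/(13k^2)}+o(1)\big)\le s^{-4}.$$
Since $s$ is large, this degree condition forces a perfect matching. Let $V^*$ be the set of vertices which lie in at most $s^{-2}\binom{n-1}{s-1}$ bad sets. By Markov's inequality, $|V^*|\ge(1-s^{-2})n$.

Let $A$ be the set of vertices which are not attached to $V^*$. By Property 3 of Definition \ref{defcover} we have $|A|\le\log^3n$, and by Property 2 we can greedily find a matching $M_0\subseteq E$ with at most $|A|$ edges which covers $A$.

Form $U_0$ by selecting each vertex of $V^*\setminus V(M_0)$ independently with probability $u$. Whp the following hold:
\begin{enumerate}[(a)]
\item $|U_0|=(1+o(1))u|V^*|$;
\item every $v\notin A$ lies in at least $u^{k-1}\ell/4$ edges $e\in E$ for which the sets $e\setminus\{v\}$ are pairwise disjoint subsets of $U_0$;
\item every $v\in V^*$ lies in at most $u^{s-1}s^{-2}\binom{n-1}{s-1}+n^{s-1.1}$ bad subsets of $U_0\cup\{v\}$.
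\end{enumerate}
Indeed, (a) and (b) follow from Lemma \ref{chernoff}. Statement (c) follows from Lemma \ref{bounded}, since each vertex other than $v$ changes the count by at most $n^{s-2}$. From now on we condition on (a)--(c), which at most doubles the probability of any event.

Given $U_0$, we extend $M_0$ inside $E$ in three steps. First, apply Property 1 to $V'=V\setminus(V(M_0)\cup U_0)$, covering all but at most $n^{1-1/(40k)}$ vertices of $V'$. Next, cover the remaining vertices of $V'$ one at a time by edges whose other vertices lie in $U_0$. This is possible by (b), because $kn^{1-1/(40k)}=o(u^{k-1}\ell)$. The uncovered vertices now all lie in $U_0$, and their number is divisible by $k$. Finally, use (b) again to add fewer than $s/k$ edges inside $U_0$, so that this number becomes divisible by $s$.

Let $U\subseteq U_0$ be the set of vertices that are still uncovered, and let $r=|U|$. Then $r\ge(1-s^{-2}-o(1))un$. By (c), among the $s$-subsets of $U$ through any given vertex, the proportion of bad ones is at most
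$$s^{-2}(1-s^{-2})^{-(s-1)}+o(1)\le\frac1{2s}.$$
So Theorem \ref{spreadDirac} provides a $(C_s/r^{s-1})$-spread random partition of $U$ into good sets. Choose a perfect matching of $G$ inside each part, and let $M$ be their union. Then $M$ is a completion of $E$.

It remains to bound $\Pr[F\subseteq M]$, where we may assume that $F$ is a matching with $a\ge1$ edges. Fix $U_0$. If $F\subseteq M$, then $V(F)\subseteq U$ and the partition of $U$ divides $F$ into $j$ nonempty groups, for some $1\le j\le a$. There are at most $\binom aj j^{a-j}\le\binom ajr^{a-j}$ ways to divide $F$ into $j$ groups, and at most $r^{sj-ka}$ ways to extend these groups to $s$-sets. Thus
$$\Pr[F\subseteq M\mid U_0]\le\sum_{j=1}^a\binom ajr^{a-j}\,r^{sj-ka}\left(\frac{C_s}{r^{s-1}}\right)^j\le\left(\frac{1+C_s}{r^{k-1}}\right)^a.$$
The left hand side is zero unless $V(F)\subseteq U_0$, and this event has probability at most $2u^{ka}$. Since $r\ge un/2$, we conclude that
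$$\Pr[F\subseteq M]\le2u^{ka}\left(\frac{1+C_s}{(un/2)^{k-1}}\right)^a\le\left(\frac{Cu}{n^{k-1}}\right)^a,$$
where $C=2^k(1+C_s)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We now put the pieces together.

\begin{proof}
Take $\gamma_0$ from Lemma \ref{fractional} and $\zeta,C$ from Lemma \ref{completion}, and let $\gamma=\min\{\gamma_0,\eps\zeta/4\}$. Let $\mathcal B\subseteq\mathcal S$ be the family of systems which have a Dirac subsystem with no perfect matching. Since $b=\Theta(n^t)$, it suffices to derive a contradiction from the assumption that
\begin{equation}\label{many}
|\mathcal B|\ge e^{-\gamma^2b/10}|\mathcal S|.
\end{equation}

For each member of $\mathcal B$, fix one such subsystem. Choose $S\in\mathcal B$ uniformly at random and let $H$ be its subsystem. Given $S$, let $e_1,\ldots,e_{2J+1}$ be independent uniformly random edges of $H$. Without conditioning on $S$, this sequence is exchangeable. Let $i$, $\omega=(e_1,\ldots,e_i)$, $\varphi_\omega$ and $\psi_\omega$ be as in Lemma \ref{pinning}. For every possible value of $\omega$, define
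$$E_\omega=\{e_1,\ldots,e_J\},\qquad G_\omega=\left\{B\in\binom Vk:\ \varphi_\omega(B)\ge\frac{\gamma}{4n^k}\right\},$$
and let $\mathcal D_\omega$ be the family of poor $d$-sets of $G_\omega$. We stress that these objects are functions of $\omega$ alone. Call $\omega$ \emph{useful} if $E_\omega$ is covering and $|\mathcal D_\omega|\le\zeta\binom nd$.

We first show that $\omega$ is useful with probability at least $1/2$. Define $g_\omega:\binom Vk\to[0,1]$ by
$$g_\omega(B)=\mathbf 1_{\{B\in G_\omega\}}\cdot|\{D\in\mathcal D_\omega:D\subseteq B\}|\Big/\binom kd.$$
There are at most $n^{2kJ}=e^{o(b)}$ possible values of $\omega$, and also $2^{kn}=e^{o(b)}$, as $t\ge2$. So by Lemma \ref{tail}, Corollary \ref{uniform} and \eqref{many}, whp $S$ is $\gamma$-uniform and is not $\gamma$-heavy on any of the functions $g_\omega$. In particular, Lemma \ref{sample} shows that whp $E_\omega$ is covering.

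Given $S$ and $\omega$, the edge $e_{i+1}$ is uniform in $H$. Hence
$$\E\,\frac{|H\setminus G_\omega|}{|H|}=\Pr[e_{i+1}\notin G_\omega]=\E\sum_{B\notin G_\omega}\varphi_\omega(B)\le\frac\gamma4.$$
By Markov's inequality, $|H\setminus G_\omega|\le\gamma b$ with probability at least $3/4$.

Suppose that all of these events occur, and count the pairs $(D,B)$ with $D\in\mathcal D_\omega$, $B\in H$ and $D\subseteq B$. We obtain
\begin{align*}
|\mathcal D_\omega|(\mu+\eps)\Delta_d&\le\binom kd\Big(\sum_{B\in S}g_\omega(B)+|H\setminus G_\omega|\Big)\\
&\le\binom kd\Big(p\sum_{B\in\binom Vk}g_\omega(B)+2\gamma b\Big)\\
&\le|\mathcal D_\omega|(\mu+\eps/2)\Delta_d+2\gamma\binom nd\Delta_d.
\end{align*}
The last line uses the definition of a poor set, together with $p\binom{n-d}{k-d}=\Delta_d$ and $\binom kdb=\binom nd\Delta_d$. It follows that $|\mathcal D_\omega|\le(4\gamma/\eps)\binom nd\le\zeta\binom nd$. So $\omega$ is useful with probability at least $3/4-o(1)\ge1/2$.

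Now fix a useful $\omega$. Let $\mathcal C_\omega$ be the set of sequences of $m$ $k$-sets whose terms include a completion $M\subseteq G_\omega$ of $E_\omega$. We compare the probabilities of $\mathcal C_\omega$ under $\varphi_\omega^{\otimes m}$ and under $\psi_\omega$.

Take an infinite sequence of independent samples from $\varphi_\omega$, and let $X$ be an independent Poisson variable with mean $m/2$. Different $k$-sets appear among the first $X$ samples independently, and each $B\in G_\omega$ appears with probability
$$1-e^{-m\varphi_\omega(B)/2}\ge\frac{\gamma m}{16n^k}\ge\frac{\gamma u\log^2n}{16n^{k-1}}\ge K_0\cdot\frac{Cu}{n^{k-1}}\cdot\log n.$$
By Lemma \ref{completion} and Theorem \ref{FKNP}, these samples include a completion with probability at least $1/2$. Whp $X\le m$, and so $\varphi_\omega^{\otimes m}(\mathcal C_\omega)\ge1/3$.

On the other hand, all of $e_1,\ldots,e_{i+m}$ are edges of $H$. If $(e_{i+1},\ldots,e_{i+m})$ belonged to $\mathcal C_\omega$, then $H$ would have a perfect matching. This never happens, so $\psi_\omega(\mathcal C_\omega)=0$.

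We have shown that $d_{TV}(\psi_\omega,\varphi_\omega^{\otimes m})\ge1/3$ for every useful $\omega$. The expectation of this distance is therefore at least $1/6$, which contradicts Lemma \ref{pinning}.
\end{proof}

\end{document}
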